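# ON THE SECONDARY TERM IN THE AVERAGE SIZE OF 2-SELMER GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We express the secondary term in the average size of the 2-Selmer groups of elliptic curves over $\mathbb Q$ as a sum of central values of quadratic $L$-functions, and prove that it is negative.

**Table of contents.**

Introduction
§1 Basic definitions
§2 Estimates of theta series
§3 The local weights
§4 The sieve
§5 The local factors
§6 The main statement

**Introduction**

Every elliptic curve over $\mathbb Q$ has a unique equation $w^2=z^3+Az+B$ with $A,B\in\mathbb Z$ such that no prime satisfies $p^4\mid A$ and $p^6\mid B$. Put $\Delta=-4A^3-27B^2$ and $H=\max(4|A|^3,27B^2)$. Bhargava and Shankar [BS] proved that the average size of the 2-Selmer group is 3 when the curves are ordered by $H$. In the tables of [BHKSSW], however, the average stays visibly below 3. Shankar and Taniguchi [ST] then proved that there are constants $C^\pm$ with

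$$\sum_{H<X,\ \pm\Delta>0}(|\mathrm{Sel}_2(E)|-3)=C^\pm X^{3/4}+O(X^{3/4-1/3804+\epsilon}).$$

Their constants are defined by analytic continuation of certain Dirichlet series. As far as we know, it has remained open whether they are negative, as the tables suggest, or even nonzero.

We prove that $C^+<0$ and $C^-<0$. Thus the average is less than 3 for all large $X$, and the deficit has exact order $X^{-1/12}$. Our main result is Theorem (6.3). It also gives a formula for the constants and improves the error term to $O(X^{3/4-1/84+\epsilon})$. The proof does not use the results of [ST].

The method comes from Yukie's work [Y] on the zeta function of the non-prehomogeneous space of binary forms. Yukie sums the theta series over the coefficients in succession until only one is left, and recognizes what remains as a Tate integral. For quartic forms this gives a pole at $s=9/2$, whose residue is a Tate integral at $1/2$. The weight which counts Selmer elements is not a Schwartz–Bruhat function, so we carry out this procedure uniformly in the congruence conditions. For $\mathrm{PGL}(2)$ one Tate integral appears for each quadratic character. We estimate their local factors and show that the term containing $\zeta(1/2)<0$ outweighs all the others together.

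Slicing by the leading coefficient is also the starting point of [ST]. Our weights use the Euler characteristic of a subtree, in the spirit of Kottwitz [K]. The lattices in §2 describe the weakly divisible forms of [BSW]. The use of class groups of cubic fields to control large square factors of $\Delta$ goes back to [SSW]. Our formula holds for every bounded semi-algebraic region of the $(A,B)$-plane, but we determine the sign only for regions symmetric under $B\mapsto-B$.

## §1 Basic definitions

We write $\square$ for the group of nonzero squares of a field, and $\mathrm{rad}(m)$ for the product of the primes dividing $m$. The measure on $\mathbb Q_p$ gives $\mathbb Z_p$ volume 1. The letter $\chi=\prod\chi_v$ denotes a character of $\mathbb A^\times/\mathbb Q^\times$ with $\chi^2=1$, and $L(s,\chi)=\prod_pL_p(s,\chi)$ is its Dirichlet $L$-function.

Let $g(z)=z^3+Az+B$, and let $E$ be the curve $w^2=g(z)$. We call $(A,B)\in\mathbb Z_p^2$ *minimal* unless $p^4\mid A$ and $p^6\mid B$. Fix a bounded semi-algebraic set $\mathcal R\subset\mathbb R^2$. For large $\lambda$, let $\mathcal E(\lambda)$ be the set of pairs $(A,B)\in\mathbb Z^2$, minimal at every prime, with $\Delta\ne0$ and $(A/\lambda^2,B/\lambda^3)\in\mathcal R$. Implied constants may depend on $\mathcal R$ and $\epsilon$.

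Let $V$ be the space of forms $f=\sum_{i=0}^4a_ix^{4-i}y^i$. The group $G=\mathrm{PGL}(2)$ acts by $\gamma f=(\det\gamma)^{-2}f((x,y)\gamma)$. The basic invariants are

$$I=12a_0a_4-3a_1a_3+a_2^2,\qquad J=72a_0a_2a_4+9a_1a_2a_3-27a_0a_3^2-27a_1^2a_4-2a_2^3.$$

We attach to $f$ the pair $(A,B)=(-I/48,-J/1728)$. We call $f$ *soluble* over a field if $w^2=f(x,y)$ has a solution there with $(x,y)\neq(0,0)$.

Let $d\gamma$ be the measure on $G(\mathbb Q_v)$ defined by a generator of the invariant top-degree forms over $\mathbb Z$. Then $G(\mathbb Z_p)$ has volume $1-p^{-2}$, and $G(\mathbb R)/G(\mathbb Z)$ has volume $2\zeta(2)$. The following facts are in [BS, §§2–3]; for (2) see also [CFS].

**Proposition (1.1)** *Assume $\Delta\neq0$.*

(1) *Over a field $k$ of characteristic 0, the $G(k)$-orbits with invariants $(A,B)$ embed in $H^1(k,E[2])$, and their stabilizers are isomorphic to $E(k)[2]$. The trivial class consists of the forms with a linear factor. The soluble orbits correspond to the image $W$ of $E(k)/2E(k)$. The everywhere locally soluble orbits over $\mathbb Q$ correspond to $\mathrm{Sel}_2(E)$.*

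(2) *If $A,B\in\mathbb Z_p$, every soluble $G(\mathbb Q_p)$-orbit meets $V(\mathbb Z_p)$.*

(3) *There is $c_1\in\mathbb Q^\times$ such that for every place $v$ and every integrable $\varphi$,*

$$\int_{V(\mathbb Q_v)}\varphi=|c_1|_v\int\frac1{|E(\mathbb Q_v)[2]|}\sum_f\int_{G(\mathbb Q_v)}\varphi(\gamma f)\,d\gamma\,dA\,dB,$$

*where $f$ runs over the orbits with invariants $(A,B)$.*

As usual we regard $H^1(k,E[2])$ as a subgroup of $k[\theta]^\times$ modulo squares, where $k[\theta]=k[z]/(g)$. If $d=g(z)\ne0$, then $\xi(z)=d(z-\theta)$ is the Kummer class of the point $(z,1)$ on the twist $dw^2=g(z)$.

**Definition (1.2)** *For a place $v$, put*

$$\kappa_v(E,\chi)=\int_{z\in\mathbb Q_v,\ \xi(z)\in W}\chi_v(g(z))\,|g(z)|_v^{-1/2}dz,\qquad h_\chi(f)=\int_{\mathbb Q_v}\chi_v(f(t,1))\,|f(t,1)|_v^{-1/2}dt.$$

*Let $\kappa_p(\chi)$ and $\kappa_\infty(\chi)$ be the integrals of $\kappa_v(E,\chi)\,dA\,dB$ over $\mathbb Z_p^2$ and over $\mathcal R$.*

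The function $h_\chi$ is $G(\mathbb Q_v)$-invariant.

**Lemma (1.3)** *There is $c_2\in\mathbb Q^\times$ such that, summing over the soluble orbits,*

$$\sum_f1=|2|_v^{-1}|E(\mathbb Q_v)[2]|,\qquad\sum_fh_\chi(f)=|c_2|_v\,|E(\mathbb Q_v)[2]|\,\kappa_v(E,\chi).$$

*Proof.* The first formula is the standard value of $|E(\mathbb Q_v)/2E(\mathbb Q_v)|$.

The 2-covering map from $w^2=f(t,1)$ to $E$ descends to a map $t\mapsto z$ of degree 4. It satisfies $g(z)\in f(t,1)\square$, and it pulls $dz/w$ back to a universal rational multiple of $dt/w$. The fibre over $z$ is the fibre over $(z,1)$ of the corresponding covering of the twist by $g(z)$. It therefore has $|E(\mathbb Q_v)[2]|$ rational points if $f$ has class $\xi(z)$, and none otherwise. A change of variables gives the second formula. ∎

Every soluble real orbit contains $4(x^3y+Axy^3+By^4)$ or a form $\alpha(x^4+y^4)+\beta x^2y^2$, for which $I=12\alpha^2+\beta^2$. So the soluble orbits with $(A,B)\in\mathcal R$ and $\Delta\ne0$ have a bounded semi-algebraic set $\mathcal S$ of representatives. Fix a compact semi-algebraic set $G_0\subset G(\mathbb R)$ of positive volume, and put

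$$\Phi(f)=\frac{\#\{(\gamma,f')\in G_0\times\mathcal S:\gamma f'=f\}}{|\mathrm{Stab}(f)|\,\mathrm{vol}(G_0)}.$$

This is a nonnegative semi-algebraic step function with bounded support. The integral $\int_{G(\mathbb R)}\Phi(\gamma f)\,d\gamma$ is 1 on the orbits of $\mathcal S$ and 0 elsewhere.

We use the fundamental domain $\mathcal F$ for $G(\mathbb R)/G(\mathbb Z)$ which consists of the elements $\gamma=k\,a(t)n(u)$, where

$$a(t)n(u)f=t^{-2}f(tx+uy,y),\qquad k\in\mathrm{SO}(2)/\{\pm1\},\quad |u|\le\tfrac12,\quad t\ge\sqrt{1-u^2}.$$

Here $d\gamma=t^{-2}dk\,dt\,du$ with $\int dk=\pi$. If $\gamma\in\mathcal F$ and $\Phi(\gamma f/\lambda)\neq0$, then $a_i\ll\lambda t^{i-2}$ for all $i$.

## §2 Estimates of theta series

In this section we sum over $a_1,\dots,a_4$ with $a_0$ fixed, and then sum over $a_0$.

For squarefree $n$ and $r\in\mathbb P^1(\mathbb Z/n)$, let $\Lambda_r\subset V(\mathbb Z)$ be the lattice defined by $p^2\mid f(r)$ and $p\mid\nabla f(r)$ for all $p\mid n$. These conditions do not depend on the primitive lift of $r$. Let $e_n(f)$ be the number of $r$ with $f\in\Lambda_r$.

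**Definition (2.1)** *For a function $\psi$ on $V(\mathbb Z)$, put*

$$\Theta(\psi,\gamma)=\sum_{f\in V(\mathbb Z),\ a_0\ne0}\psi(f)\Phi(\gamma f/\lambda),\qquad N(\psi)=\int_{\mathcal F}\Theta(\psi,\gamma)\,d\gamma.$$

*We say that $\psi=\prod\psi_p$ has type $(n,q)$ if $\psi=e_n\psi'$, where $(n,q)=1$ and $\psi'$ is a $G(\mathbb Z/q)$-invariant function on $V(\mathbb Z/q)$.*

For such $\psi$, let $\bar\psi$ be its mean, and let $\nu_\psi(a)$ be its mean over the forms with $a_0=a$. Put $\mu(\psi)=n^{-2}\overline{|\psi'|}$.

**Lemma (2.2)** *For $y>0$ and either sign,*

$$\sum_{0<\pm a\le y}\nu_{|\psi|}(a)\ll(nq)^\epsilon\mu(\psi)y,\qquad\sum_{0<\pm a\le y}\nu_\psi(a)=\bar\psi y+O((nq)^{1+\epsilon}\mu(\psi)).$$

*Proof.* Write $n=n_0n_1$. There are $n_1$ points $r$ which equal $(1:0)$ at exactly the primes dividing $n_0$. For such $r$, the forms in $\Lambda_r$ with $a_0=a$ exist if and only if $n_0^2\mid a$. They then form a coset of a lattice $\Lambda_r^0\subset\mathbb Z^4$ of index $n^3/n_0^2$. Hence

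$$\nu_\psi(a)=\nu_{\psi'}(a)\sum_{n_0n_1=n,\ n_0^2\mid a}n_0^{-1}n_1^{-2}.$$

The second estimate follows because $\nu_{\psi'}$ has period $q$.

The diagonal torus shows that $\nu_{|\psi'|}$ is invariant under multiplication by squares of units modulo $q$. The orbit of $a$ has $\gg q^{1-\epsilon}/(a,q)$ elements, so $\nu_{|\psi'|}(a)\ll q^\epsilon(a,q)\overline{|\psi'|}$. This gives the first estimate. ∎

For a function $\psi_p$ on $V(\mathbb Z_p)$, define the local Tate integral

$$T_p(\psi_p,\chi,s)=(1-p^{-1})^{-1}\int_{V(\mathbb Z_p)}\psi_p(f)\chi_p(a_0)|a_0|_p^{s-1}df.$$

For $\psi_p=1$ this is $L_p(s,\chi)$ if $\chi_p$ is unramified, and 0 otherwise. Put

$$\Sigma(\psi)=\frac12\sum_\chi L(\tfrac12,\chi)\Big(\int_{V(\mathbb R)}\Phi h_\chi\Big)\prod_p\frac{T_p(\psi_p,\chi,\frac12)}{L_p(\frac12,\chi)}.$$

For $\psi$ of type $(n,q)$ this is a finite sum.

**Proposition (2.3)** *Let $\psi$ have type $(n,q)$ with $nq\le\lambda^2$, and put $\tau=nq/\lambda$. Then*

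$$N(\psi)=2\zeta(2)\bar\psi\lambda^5\int\Phi+\lambda^{9/2}\Sigma(\psi)+O(\lambda^{5+\epsilon}\mu(\psi)\tau(1+\tau)^3).$$

*Moreover $N(\psi)\ll\lambda^{5+\epsilon}\mu(\psi)(1+\tau)^4$.*

*Proof.* We use the following form of Davenport's lemma [D]. Suppose that a lattice in $\mathbb R^4$ contains independent vectors of lengths $\delta_1,\dots,\delta_4$. Let $\Psi$ be a semi-algebraic step function with bounded values, support and complexity. Then the sum of $\Psi$ over any coset of the lattice is

$$\mathrm{covol}^{-1}\Big(\int\Psi+O\big(\textstyle\prod_i(1+\delta_i)-1\big)\Big).$$

To see this, apply Davenport's lemma in the coordinates given by a reduced basis.

Fix $\gamma\in\mathcal F$, $a\ne0$ and $r$, and write $n=n_0n_1$ as above. We apply this estimate to the cosets of $q\Lambda_r^0$. On $a_0=0$, the length of $\gamma f/\lambda$ is comparable to $\|f\|/\lambda$, where $\|f\|=\max_i|a_i|t^{2-i}$.

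Consider the lattice of linear forms $\alpha x+\beta y$ vanishing at $r$ modulo $n_1$, with norm $\max(|\alpha|,|\beta|/t)$. Let $L_1,L_2$ be a reduced basis, with norms $\ell_1\le\ell_2$. Then $\ell_1\ell_2\asymp n_1/t$. The forms $y^2L_iL_j$ lie in $\Lambda^0_r$ and have norm $\ll\ell_i\ell_j$.

We need a fourth vector. If $L_1$ involves $x$, take $n_0xyL_1^2$, of norm $\ll n$. Otherwise $L_1=\pm n_1y$ and $\ell_2\asymp1$, and we take $n_0xyL_2^2$, of norm $\ll n_0t$. Thus we may take

$$\delta_1,\delta_2\ll\tau,\qquad\delta_3\ll q\ell_2^2/\lambda,\qquad\delta_4\ll t\tau.$$

Next we average $\ell_2^2$ over $r$ modulo $n_1$. A form $\alpha x+\beta y$ with $\alpha\ne0$ vanishes at $(\alpha,n_1)$ values of $r$ if $(\alpha,n_1)\mid\beta$, and at none otherwise. Summing over the possible $L_1$ gives

$$\sum_r\ell_1^{-2}\ll tn^\epsilon+t^2/n_1.$$

So the mean of $\ell_2^2$ is $\ll n^{1+\epsilon}$, and the mean of $\prod(1+\delta_i)-1$ is $\ll n^\epsilon t\tau(1+\tau)^3$.

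Put $R_k(y)=\int\Phi(k(y,a_1,\dots,a_4))\,da_1\cdots da_4$. We sum over $r$, over the classes modulo $q$, and over $0<|a|\ll\lambda/t^2$. By (2.2),

$$\Theta(\psi,\gamma)=\lambda^4t^2\sum_{a\ne0}\nu_\psi(a)R_k(at^2/\lambda)+O(\lambda^{5+\epsilon}\mu(\psi)t\tau(1+\tau)^3).$$

The error is absent when $t$ exceeds a constant times $\lambda^{1/2}$, so its integral over $\mathcal F$ is acceptable. Another application of (2.2) gives the stated upper bound for $N(\psi)$.

The function $\Phi(k\,\cdot)$ has uniformly bounded variation on every line, so $R_k$ has uniformly bounded variation. By (2.2) and partial summation,

$$M_k(y):=\sum_{a\ne0}\nu_\psi(a)R_k(a/y)-y\bar\psi\int\Phi\ \ll\ (nq)^\epsilon\mu(\psi)\min(y,nq).$$

The subtracted term gives the main term of $N(\psi)$. In the integral of $M_k$ we may replace $\mathcal F$ by the set $|u|\le\frac12$, $t>0$, at a cost of $O(\lambda^{4+\epsilon}nq\,\mu(\psi))$. What remains is

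$$\lambda^4\int\!\!\int_0^\infty M_k(\lambda/t^2)\,dt\,dk=\frac{\lambda^{9/2}}2\int\!\!\int_0^\infty M_k(y)y^{-3/2}dy\,dk.$$

Let $D^\pm(s)=\sum_{a>0}\nu_\psi(\pm a)a^{-s}$. Splitting the integral at $y=1$ and continuing analytically from $\mathrm{Re}(s)>1$ gives

$$\int_0^\infty M_k(y)y^{-s-1}dy=\sum_\pm D^\pm(s)\int_0^\infty R_k(\pm y)y^{s-1}dy\qquad(0<\mathrm{Re}(s)<1).$$

Since $\nu_\psi$ is invariant under squares in $\widehat{\mathbb Z}^\times$, orthogonality of characters gives

$$D^\pm(s)=\sum_\chi\chi_\infty(\pm1)\prod_pT_p(\psi_p,\chi,s).$$

Finally, $\sum_\pm\chi_\infty(\pm1)\iint R_k(\pm y)y^{-1/2}dy\,dk=\int\Phi h_\chi$. Taking $s=1/2$ produces $\lambda^{9/2}\Sigma(\psi)$. ∎

## §3 The local weights

Let $s_p(f)=1$ if $f$ is soluble over $\mathbb Q_p$ and $(A,B)$ is integral and minimal at $p$. Let $s_p(f)=0$ otherwise. Let $m_p(f)$ be the number of cosets $G(\mathbb Z_p)\gamma$ in $G(\mathbb Q_p)$ such that $\gamma f$ is integral.

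**Definition (3.1)** *Put $\phi_p=(1-\frac12e_p)s_p$ on $V(\mathbb Z_p)$, and $\phi_p=0$ elsewhere.*

Suppose $p\ge5$. If $p^2\nmid f$, then $e_p(f)\le4$. If $p^2\mid f$, then $s_p(f)=0$. So $|\phi_p|\le1$ for $p\ge5$.

**Lemma (3.2)** *If $\Delta\ne0$, then $\sum_{\gamma\in G(\mathbb Z_p)\backslash G(\mathbb Q_p)}\phi_p(\gamma f)=s_p(f)$.*

*Proof.* The cosets are the vertices of the Bruhat–Tits tree. Suppose $f$ is integral. In suitable coordinates, a path from the base vertex consists of the elements $\mathrm{diag}(1,p^j)$. The form is integral at the $j$-th vertex if and only if $p^{2j}\mid a_0$ and $p^j\mid a_1$, and this forces $p^{2j}\mid I^3-J^2/4$.

So the vertices at which $f$ is integral form a finite subtree, and $e_p$ is the valency in this subtree. If $s_p(f)=1$, the subtree is nonempty by (1.1)(2). The sum is then the number of vertices minus the number of edges, which is 1. ∎

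**Proposition (3.3)** *There are an absolute constant $C$ and $G(\mathbb Z_p)$-invariant functions $\psi_{p,i},u_{p,i}$ $(i\ge1)$ on $V(\mathbb Z_p)$ with the following properties.*

(1) $|\phi_p-1-\sum_{j<i}\psi_{p,j}|\le u_{p,i}$ *and* $|\psi_{p,i}|\le Cu_{p,i}$.

(2) *The function $u_{p,i}$ has period $p^i$ and integral at most $Cp^{-i-1}$. The function $\psi_{p,i}$ has period at most $p^{3i/2}$ if $p\ge5$, and at most $Cp^i$ if $p\le3$. The exception is $p\ge5$, $i=1$, where these statements hold for $u_{p,1}-e_p$ and $\psi_{p,1}+\frac12e_p$.*

*Proof.* Let $Y_i$ be the set of $f$ for which some primitive vector $r$ satisfies $p^i\mid f(r)$ and $p^{\lceil i/2\rceil}\mid\nabla f(r)$. This condition depends only on $r\in\mathbb P^1(\mathbb Z/p^{\lceil i/2\rceil})$. So $Y_i$ has period $p^i$ and measure $\ll p^{-i}$.

Let $f\notin Y_{i+1}$. Then either every primitive value of $f$ has valuation at most $i$, or Hensel's lemma gives a root of $f$. So solubility outside $Y_{i+1}$ depends only on $f$ modulo $p^{i+1}$, or modulo $2^{i+3}$ if $p=2$.

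In each case below we define functions $\phi^{[i]}$, with $\phi^{[0]}=1$, and put $\psi_{p,i}=\phi^{[i]}-\phi^{[i-1]}$.

If $p\le3$, let $\phi^{[i]}$ be $\phi_p$ outside $Y_{i+1}$ and 0 on $Y_{i+1}$, for $i\geq1$. We take $u_{p,1}$ constant, and $u_{p,i}$ a constant multiple of $1_{Y_i}$ for $i\ge2$.

Let $p\ge5$. Call $f$ *degenerate* if its reduction modulo $p$ is a constant, possibly zero, times a square. A nondegenerate form is soluble, since the reduced curve is geometrically irreducible of arithmetic genus one and so has a smooth $\mathbb F_p$-point.

Let $U_1$ consist of the degenerate forms and the forms with $p\mid I$, $p\mid J$. For $i\ge2$, let $U_i$ consist of the degenerate forms in $Y_i$ together with, if $i\le4$, the forms with $p^i\mid I$, $p\mid J$. These sets decrease, and $U_i$ has period $p^i$.

We claim that $U_i$ has measure $\ll p^{-i-1}$. The set $U_1$ has codimension two modulo $p$. For $r=(1,0)$ in the definition of $Y_i$, degeneracy imposes the further condition $p\mid a_3^2-4a_2a_4$. Finally, $I$ is a nondegenerate quadratic form, so $p^i\mid I$ holds for a proportion $p^{1-i}$ of the lifts of each nonzero solution modulo $p$. The forms divisible by $p$ have measure $p^{-5}$. This proves the claim.

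Let $U^*$ be the set of forms whose reduction is a nonresidue times a nonzero square. Put

$$\phi^{[1]}=1-\tfrac12e_p-1_{U^*},\qquad\phi^{[i]}=\phi_p\,(1-1_{U_{i+1}})\quad(i\ge2).$$

A degenerate form outside $U_2$ is nonzero modulo $p$ and has $e_p=0$. Its values at the zeros of its reduction have valuation exactly one. So it is insoluble precisely when it lies in $U^*$. Also $(A,B)$ is minimal outside $U_2$. Hence $\phi_p=\phi^{[1]}$ outside $U_2$.

For $i=2,3$, minimality is automatic outside $U_{i+1}$, and in general it depends only on $f$ modulo $p^6$. So $\phi^{[i]}$ has period $p^{\lfloor3i/2\rfloor}$ for $i\ge2$. We may therefore take

$$u_{p,1}=e_p+2\cdot1_{U_1},\qquad u_{p,2}=4\cdot1_{U_2}+p\,1_{p^2V(\mathbb Z_p)},\qquad u_{p,i}=1_{U_i}\quad(i\ge3).$$

The second inequality in (1) follows from the first, since $u_{p,i+1}\ll u_{p,i}$. ∎

## §4 The sieve

Let $\phi=\prod_{p\le\lambda}\phi_p$. This function is bounded independently of $\lambda$.

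**Proposition (4.1)** *We have*

$$\sum_{E\in\mathcal E(\lambda)}(|\mathrm{Sel}_2(E)|-1)=N(\phi)+O(\lambda^{13/3+\epsilon}).$$

*Proof.* Forms with $a_0=0$ have a linear factor. For given $\gamma\in\mathcal F$, only $O(\lambda^{4+\epsilon})$ other forms with a rational linear factor occur in $\Theta(\phi,\gamma)$. Indeed, there are $O(\lambda^4)$ with $a_4=0$. If $a_0a_4\ne0$, then $a_0,a_4$ leave $O(\lambda^\epsilon)$ choices for the factor, and $a_3$ is determined by the other data.

So up to $O(\lambda^{4+\epsilon})$ we may sum over the forms without a rational linear factor. We unfold the integral, and use (3.2) and the fact that $G$ has class number one. This gives

$$\sum_f\frac1{|E(\mathbb Q)[2]|}\prod_{p\le\lambda}s_p(f)\prod_{p>\lambda}m_p(f).\tag{4.2}$$

Here $f$ runs over the nontrivial $G(\mathbb Q)$-orbits which are soluble over $\mathbb R$ and have invariants in $\mathcal E(\lambda)$. Minimality at $p>\lambda$ is automatic.

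The product over $p>\lambda$ is bounded. Indeed, only boundedly many such primes divide $\Delta$, and the corresponding subtrees have bounded diameter and valency at most 4.

The classes contributing to (4.2) are soluble at all primes not dividing $\Delta$. Their number for a given $E$ is therefore $\ll\lambda^\epsilon|\mathrm{Cl}(K)[2]|$, where $K=\mathbb Q[\theta]$. The same bound holds for $|\mathrm{Sel}_2(E)|$. There are $O(\lambda^3)$ curves with $g$ reducible, and by genus theory they contribute $O(\lambda^{3+\epsilon})$ to each side.

Suppose $K$ is a field and $p>\lambda$. If an integral form has $e_p>0$ or is degenerate, then $p^2\mid\Delta$. If moreover $p\mid I$, the formula for $J$ shows that $p^2\mid J$, so $p^3\mid\Delta$. Now $p^3$ does not divide the discriminant $D_K$, and $p^2\mid D_K$ implies $p\mid A$. In either case $p$ divides the index of $\mathbb Z[\theta]$ in $\mathcal O_K$.

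If $p$ does not divide this index, it follows that $m_p=s_p$. So (4.2) counts the nontrivial Selmer elements correctly, except for curves whose index exceeds $\lambda$. These satisfy $|D_K|\ll\lambda^4$.

Such a curve is determined by a nonzero element $\theta\in\mathcal O_K$ of trace zero whose conjugates are $O(\lambda)$. The lattice of trace zero elements has covolume $\asymp|D_K|^{1/2}$ and first minimum $\gg|D_K|^{1/6}$. So each $K$ gives

$$\ll\lambda^2|D_K|^{-1/2}+\lambda|D_K|^{-1/6}$$

curves. Bhargava [B] proved that $\sum_{|D_K|\le Y}|\mathrm{Cl}(K)[2]|\ll Y$ for cubic fields. By partial summation, the exceptional curves contribute $O(\lambda^{13/3+\epsilon})$. ∎

**Definition (4.3)** *Put*

$$C(\mathcal R)=\frac1{2\zeta(9)}\sum_\chi L(\tfrac12,\chi)\,\kappa_\infty(\chi)\prod_p\frac{\kappa_p(\chi)}{L_p(\frac12,\chi)}.$$

**Proposition (4.4)** *This series converges absolutely, and*

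$$N(\phi)=\frac{2\,\mathrm{area}(\mathcal R)}{\zeta(10)}\lambda^5+C(\mathcal R)\lambda^{9/2}+O(\lambda^{31/7+\epsilon}).$$

*Proof.* For $m=\prod p^{i_p}$, put $\psi_m=\prod\psi_{p,i_p}$ and $u_m=\prod u_{p,i_p}$. By (3.3), each of these is a sum of $O(m^\epsilon)$ functions of some type $(n,q)$ with

$$\mu\ll m^{\epsilon-1}/\mathrm{rad}(m).$$

For $\psi_m$ we have $nq\ll m^{3/2}$, and for $u_m$ we have $nq\le m$. We shall use $\sum_{m\le M}1/\mathrm{rad}(m)\ll M^\epsilon$.

Let $M=\lambda^{4/7}$. Expanding the factors of $\phi$ in decreasing order of the primes gives

$$\phi=\sum_{m\le M}\psi_m+\sum_{(m,p)}\psi_m\Big(\phi_p-1-\sum_{j\le k}\psi_{p,j}\Big)\prod_{p'<p}\phi_{p'}.$$

In the second sum $p\le\lambda$, the integer $m\le M$ has all its prime factors in $(p,\lambda]$, and $k\ge0$ is maximal with $mp^k\le M$.

The integer $m'=mp^{k+1}$ exceeds $M$ and determines $(m,p)$. If $m>1$ or $k>0$, then $p\le M$, so $m'\le M^2$. Otherwise $m'=p\le\lambda\le M^2$. Hence

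$$\Big|\phi-\sum_{m\le M}\psi_m\Big|\ll\lambda^\epsilon\sum_{M<m\le M^2}u_m.$$

By the upper bound in (2.3), the right side contributes

$$\ll\lambda^{5+\epsilon}(M^{-1}+M^6\lambda^{-4})\ll\lambda^{31/7+\epsilon}.$$

We apply the asymptotic formula in (2.3) to the terms $m\le M$. The errors total $O(\lambda^{4+\epsilon}M^{1/2})$. Completing the sum $\sum\bar\psi_m$ to $\prod_p\int\phi_p$ costs $O(\lambda^{5+\epsilon}/M)$.

The period and integral of $u_{p,i}$, together with the formula for $\nu_{e_p}$ in (2.2), give

$$T_p(\psi_{p,i},\chi,\tfrac12)\ll\int u_{p,i}|a_0|_p^{-1/2}\ll p^{-1-i/2}.$$

Only characters unramified outside $m$ occur in $\Sigma(\psi_m)$. By the convexity bound for $L(\frac12,\chi)$, the sum of the absolute values of its terms is

$$\ll m^{\epsilon-1/2}\,\mathrm{rad}(m)^{-3/4}.$$

So the double sum over $m$ and $\chi$ converges absolutely. Completing it costs $O(\lambda^{9/2+\epsilon}M^{-1/4})$, and the completed sum is $\Sigma(\prod_p\phi_p)$.

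It remains to evaluate the local integrals. By (3.2),

$$\int_{G(\mathbb Q_p)}\phi_p(\gamma f)\,d\gamma=(1-p^{-2})s_p(f).$$

So (1.1)(3) and (1.3) give

$$\int\phi_p=|c_1/2|_p(1-p^{-2})(1-p^{-10}),\qquad\int\Phi=|c_1/2|\,\mathrm{area}(\mathcal R).$$

The product formula gives the first term of the proposition.

Next, $\mathbb P^1(\mathbb Z_p)$ has volume $1+p^{-1}$, so invariance under $G(\mathbb Z_p)$ gives

$$T_p(\phi_p,\chi,\tfrac12)=(1-p^{-2})^{-1}\int\phi_ph_\chi.$$

By (1.1)(3) and (1.3), this is $|c_1c_2|_p$ times the integral of $\kappa_p(E,\chi)$ over the minimal pairs. The substitution $(A,B)\mapsto(p^4A,p^6B)$ multiplies $\kappa_p(E,\chi)$ by $p$ and the measure by $p^{-10}$. Therefore

$$T_p(\phi_p,\chi,\tfrac12)=|c_1c_2|_p(1-p^{-9})\kappa_p(\chi).$$

Similarly $\int\Phi h_\chi=|c_1c_2|\kappa_\infty(\chi)$. The product formula now gives the second term. ∎

## §5 The local factors

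We first make the condition $\xi(z)\in W$ explicit. Write $g(z+Z)=Z^3+b_2Z^2+b_4Z+d$. The twist by $d$ is

$$w^2=Z^3+db_2Z^2+d^2b_4Z+d^4,$$

and $\xi(z)$ is the class of its point $(0,d^2)$. The lines of slope $dt$ through this point give the corresponding 2-covering $w^2=F(t)$, where

$$F(t)=(dt^2-b_2)^2-4b_4+8dt.\tag{5.1}$$

Twisting back, we see that $\xi(z)\in W$ if and only if the quartic $dF$ is soluble.

Let $(z,A,B)$ be uniformly distributed in $\mathbb Z_p^3$. Then $b_2=3z$, $b_4$ and $d$ are independent, and $b_4,d$ are uniform in $\mathbb Z_p$. Let $\sigma(d)$ be the probability, for given $d$, that $dF$ is soluble. The part of $\kappa_p(\chi)$ with $z\in\mathbb Z_p$ is the integral of $\chi_p(d)|d|_p^{-1/2}\sigma(d)$ over $d\in\mathbb Z_p$. If $d$ is a square, then $\sigma(d)=1$.

**Proposition (5.2)** *Let $p$ be odd, and put $\alpha_p=\kappa_p(1)/L_p(\frac12,1)$. Then $\alpha_p\ge1-\frac{25}{16}p^{-2}$, and*

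$$\left|\frac{\kappa_p(\chi)}{L_p(\frac12,\chi)}\right|\le\begin{cases}\alpha_p+2p^{-5/2}&\text{if }\chi_p\text{ is unramified},\\ \frac12(p^{-2}+p^{-7/2})&\text{if }\chi_p\text{ is ramified}.\end{cases}$$

*Proof.* If $z\notin\mathbb Z_p$, then $\xi(z)$ is trivial and $g(z)\in z\square$. Now let $z\in\mathbb Z_p$. Write $d=p^ku$ with $u$ a unit, and put $D=b_2^2-4b_4$.

(a) If $k=0$, then $F$ is nondegenerate because of its linear term. So $\sigma(d)=1$.

(b) If $k\ge2$ is even, put $t=s/p^{k/2}$. Then $F\equiv(us^2-b_2)^2-4b_4$ modulo $p$, which is nondegenerate if $p\nmid b_4$. So $\sigma(d)\ge1-p^{-1}$.

(c) If $k=1$, we need $F/d=dt^4-2b_2t^2+8t+D/d$ to be a square. This forces $t\in\mathbb Z_p$ and $p\mid D$. Assume $p\mid D$.

If $p\mid b_2$, the polynomial $F/d$ takes every value in $\mathbb Z_p$. Otherwise, expanding at its critical point shows that its values are $D'-2b_2s^2$ with $s\in\mathbb Z_p$, where $D'$ is uniform in $\mathbb Z_p$. These include a square unless $-2b_2$ is a nonresidue and $p\mid D'$. So $\sigma(d)$ is independent of $u$, and

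$$p^{-1}-\tfrac12p^{-2}\le\sigma(d)\le p^{-1}.$$

(d) If $k\ge3$ is odd, put $t=s/p^{(k-1)/2}$. For nonintegral $s$, the value of $F$ is a square. For integral $s$, we have $F\equiv D-2pb_2us^2$ modulo $p^2$. So again $p\mid D$ is necessary.

Suppose that $p$ divides $D$ exactly. Then $dF$ is always soluble if $p\nmid b_2$, and is soluble with probability $\frac12$ if $p\mid b_2$. Thus, as $u$ varies, $\sigma(d)$ stays in an interval of length $p^{-2}$, and

$$\tfrac12(p^{-1}-p^{-2})\le\sigma(d)\le p^{-1}.$$

Suppose $\chi_p$ is ramified. Nonintegral $z$ and the cases (a), (c) contribute 0. Case (b) contributes at most $\frac12p^{-2}$ in absolute value, and case (d) at most $\frac12p^{-7/2}$.

Suppose $\chi_p$ is unramified, and put $x=\chi_p(p)p^{-1/2}$. Let $\sigma_k$ be the mean of $\sigma(p^ku)$ over $u$. Then

$$\kappa_p(\chi)=(1-x^2)\Big(\sum_{k\ge1}x^k+\sum_{k\ge0}\sigma_kx^k\Big)=1+x+x^2+x^3-\beta_0-\beta_1x,$$

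where

$$\beta_0=(1-p^{-1})\sum_{k\ge2\text{ even}}p^{-k/2}(1-\sigma_k),\qquad\beta_1=(1-p^{-1})\sum_{k\text{ odd}}p^{(1-k)/2}(p^{-1}-\sigma_k).$$

By (b)–(d), $0\le\beta_0\le\frac12p^{-2}$ and $0\le\beta_1\le p^{-2}$. We have

$$\kappa_p(\chi)/L_p(\tfrac12,\chi)=1-p^{-2}-(1-x)(\beta_0+\beta_1x)>0.$$

For $x>0$, the inequality $(1-x)(\frac12+x)\le\frac9{16}$ gives the bound for $\alpha_p$. The value at $-p^{-1/2}$ minus the value at $p^{-1/2}$ is $2p^{-1/2}(\beta_1-\beta_0)\le2p^{-5/2}$. ∎

**Proposition (5.3)** *We have $\kappa_2(1)>0$. The ratio $|\kappa_2(\chi)|/\kappa_2(1)$ is at most $0.45$ if $\chi_2$ is nontrivial and unramified, at most $0.22$ if $\chi_2$ has conductor 4, and at most $0.11$ if $\chi_2$ has conductor 8.*

*Proof.* For a class $\delta\in\mathbb Q_2^\times/\square$, let $\omega(\delta)$ be 8 times the part of $\kappa_2(1)$ on which $g(z)\in\delta$. Then $8\kappa_2(\chi)=\sum_\delta\chi_2(\delta)\omega(\delta)$.

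First let $|z|_2=2^k$ with $k\ge1$. For fixed $E$, the value $g(z)$ is equidistributed among the four classes whose valuation has the parity of $k$. Modulo squares,

$$\xi(z)=(1+A/z^2+B/z^3)(1-\theta/z).$$

This is trivial for $k\ge3$. For $k=2$ it is $1+4\theta$, independently of $z$. Since some such $z$ makes $g(z)$ a square, $1+4\theta\in W$. For $k=1$, changing $z$ multiplies $\xi(z)$ by 1 or by $1+4\theta$, so membership in $W$ does not depend on $z$.

Hence nonintegral $z$ contribute 1 to each unit class. They contribute $(1+\eta)/\sqrt2$ to each other class, where $\eta\in[0,1]$ does not depend on the class.

Now let $z\in\mathbb Z_2$. The values $d\in2^ku\square$ of valuation $k$ contribute $2^{-k/2}\sigma(2^ku)$, where $u\in\{1,3,5,7\}$. Indeed, every unit is a cube, and the substitution $(b_2,b_4,d)\mapsto(cb_2,c^2b_4,c^3d)$ replaces $F(t)$ by $c^2F(ct)$. So we may put $d=2^k$ in (5.1), and ask whether $F$ represents the class $2^ku\square$.

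Put $j=\lfloor k/2\rfloor$ and $t=s/2^j$. For nonintegral $s$, the value of $F$ is a square. Write an integral $s$ as $s_0+2r$ with $s_0\in\{0,1\}$.

*Even $k$.* If $s\not\equiv b_2$ modulo 2, then $F\equiv1+4b_4$ modulo 8. Otherwise put $n=(s_0-b_2)/2$. Then $F=4(c+4h(r))$, where

$$c=n^2-b_4+2^{j+1}s_0,\qquad h(r)=2^jr+nr(s_0+r)+r^2(s_0+r)^2.$$

*Odd $k$.* An odd valuation requires $b_2=2n$ to be even, which has probability $\frac12$. It also requires $s_0\equiv n+b_4$ modulo 2. Then $F=8(c+4h(r))$, where

$$2c=(s_0-n)^2-b_4+2^{j+2}s_0,\qquad h(r)=2^jr+(s_0-n)r(s_0+r)+2r^2(s_0+r)^2.$$

In both cases $s_0,n,c$ are independent and uniform. Let $\pi_k(u)$ be the probability that $c+4h(\mathbb Z_2)$ meets $u\square$. This event requires $c\equiv u$ or $0$ modulo 4, and it occurs if $c\in u\square$. Hence

$$\tfrac16\le\pi_k(u)\le\tfrac12.$$

For $k=0,1$, Hensel's lemma gives the following table. Its middle columns list $(s_0,n)$ modulo 2.

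| values of $h$ | $k=0$ | $k=1$ | probability of meeting $u\square$ |
|---|---|---|---|
| all of $\mathbb Z_2$ | $(1,0),(0,1)$ | $(0,0),(1,1)$ | $1/2$ |
| all of $2\mathbb Z_2$ | $(0,0)$ | $(0,1)$ | $3/8$ |
| both parities | $(1,1)$ | $(1,0)$ | between $5/16$ and $1/2$ |

In the last row, $c\equiv u$ modulo 4 always succeeds. If $4\mid c$, we choose $r\in\{0,1\}$ so that $c/4+h(r)$ is odd, and this succeeds with probability $\frac14$. It follows that

$$\tfrac{27}{64}\le\pi_k(u)\le\tfrac{15}{32}\qquad(k=0,1).$$

For odd $k$ we have $\sigma(2^ku)=\frac12\pi_k(u)$. For even $k$ and $u=3,7$ we have $\sigma(2^ku)=\pi_k(u)$.

For even $k$ and $u=5$, every odd $b_4$ succeeds. Conditionally on $b_4$ being even, $c$ is still uniform, so $\frac7{12}\le\sigma(5\cdot 2^k)\le\frac34$. In this situation $c\equiv n$ modulo 2. For $k=0$, the table then shows that the necessary condition $c\equiv0,1$ modulo 4 is sufficient. So $\sigma(5)=\frac34$.

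Summing over $k$, we obtain

$$\omega(1)=3,\qquad\omega(5)\in[2.33,\,2.5],\qquad\omega(3),\omega(7)\in[1.588,\,1.969],$$
$$\omega(2u)-\eta/\sqrt2\in[0.915,\,1.050].$$

So $8\kappa_2(1)\ge12.16$. The unit classes have total between $8.5$ and $9.438$, and the other classes have total between $3.66$ and $7.04$. The three ratios are therefore at most

$$\frac{9.438-3.66}{9.438+3.66},\qquad\frac{5.5-3.176+0.27}{12.16},\qquad\frac{0.67+0.381+0.27}{12.16}.$$

These are less than $0.45$, $0.22$ and $0.11$. ∎

**Lemma (5.4)** *Suppose that $\mathcal R$ has positive area and is invariant under $B\mapsto-B$. Then $\kappa_\infty(\chi)=\kappa_\infty(1)>0$ for even $\chi$, and $0\le\kappa_\infty(\chi)\le\frac13\kappa_\infty(1)$ for odd $\chi$.*

*Proof.* Put $\Omega^\pm=\int_{\pm g>0}|g|^{-1/2}dz$. If $\Delta<0$, then $H^1(\mathbb R,E[2])=0$, so

$$\kappa_\infty(E,\chi)=\Omega^++\chi_\infty(-1)\Omega^-.$$

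If $\Delta>0$, the two intervals on which $g<0$ contribute equally to $\Omega^-$. Only the unbounded one has $\xi(z)\in W$. So

$$\kappa_\infty(E,\chi)=\Omega^++\tfrac12\chi_\infty(-1)\Omega^-.$$

The map $B\mapsto-B$ preserves $\Delta$ and interchanges $\Omega^+$ and $\Omega^-$. The lemma follows. ∎

## §6 The main statement

We need only a crude bound for the central values. Put $L^*(\chi)=L(\frac12,\chi)/L_2(\frac12,\chi)$, and let $\varphi$ be Euler's function.

**Lemma (6.1)** *Let $\chi\neq1$ have conductor $\mathfrak f$, and let $\mathfrak f'=\mathrm{lcm}(2,\mathfrak f)$. If $\chi$ is even, then*

$$|L(\tfrac12,\chi)|\le\sqrt{\varphi(\mathfrak f)},\qquad|L^*(\chi)|\le\sqrt{\varphi(\mathfrak f')/2}.$$

*If $\chi$ is odd, the same bounds hold with an extra factor $\sqrt2$.*

*Proof.* The partial sums of a nonprincipal real character modulo $m$ are at most $\varphi(m)/2$ in absolute value. For an even character the sum over half a period vanishes, so they are at most $\varphi(m)/4$.

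Let $S$ be the largest absolute value of a partial sum. Partial summation bounds the series at $1/2$ by $\sum_{j\le S}j^{-1/2}\le2\sqrt S$. If the character is supported on odd integers, the bound is $\sum_{j\le S}(2j-1)^{-1/2}\le\sqrt{2S}$. ∎

**Proposition (6.2)** *If $\mathcal R$ is as in (5.4), then $C(\mathcal R)<0$.*

*Proof.* We divide the series in (4.3) by the positive number $\kappa_\infty(1)\kappa_2(1)\prod_{p>2}\alpha_p$. The trivial character then contributes

$$(1-2^{-1/2})\zeta(\tfrac12)<-0.427.$$

For odd $p$, put

$$\rho_p=1+\frac{2p^{-5/2}}{\alpha_p},\qquad\vartheta_p=\frac{p^{-2}+p^{-7/2}}{2\alpha_p\rho_p},\qquad\rho=\prod_{p>2}\rho_p.$$

Let $q$ be the odd part of the conductor of $\chi$. By (5.2) and (5.4), the term of $\chi$ has absolute value at most

$$w(\chi)\,\rho\prod_{p\mid q}\vartheta_p,\qquad w(\chi)=\varepsilon(\chi)\,|L^*(\chi)|\,\frac{|\kappa_2(\chi)|}{\kappa_2(1)}.$$

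Here $\varepsilon(\chi)$ is 1 for even $\chi$ and $\frac13$ for odd $\chi$.

The nontrivial characters with $q=1$ have discriminants $8,-4,-8$. Their central values are $0.3736\ldots$, $0.6676\ldots$ and $1.1004\ldots$. By (5.3), their weights $w(\chi)$ total at most

$$0.11\cdot0.374+\tfrac13(0.22\cdot0.668+0.11\cdot1.101)<0.131.$$

Each odd squarefree $q>1$ gives four characters. By (5.3) and (6.1), the ratio $w(\chi)/\sqrt{\varphi(q)}$ has the following upper bounds.

| conductor | $\chi$ even | $\chi$ odd |
|---|---|---|
| $q$, with $\chi_2=1$ | 0.293 | 0.139 |
| $q$, with $\chi_2\ne1$ | 0.319 | 0.150 |
| $4q$ | 0.220 | 0.104 |
| $8q$ | 0.156 | 0.074 |

The characters of conductors $q$ and $4q$ have opposite parities, and so do the two characters of conductor $8q$. So the four weights total at most $0.66\sqrt{\varphi(q)}$.

The lower bound for $\alpha_p$ in (5.2) gives the following upper bounds.

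| $p$ | 3 | 5 | 7 | $\ge11$ |
|---|---|---|---|---|
| $\rho_p$ | 1.156 | 1.039 | 1.016 | $1+2.03p^{-5/2}$ |
| $\vartheta_p\sqrt{p-1}$ | 0.099 | 0.045 | 0.027 | $0.53p^{-3/2}$ |

Comparison with the sum over odd integers gives $\sum_{p\ge11}p^{-5/2}<0.011$. Also

$$\sum_{p\ge11}p^{-3/2}\le\log\Big(\zeta(\tfrac32)\prod_{p\le7}(1-p^{-3/2})\Big)<0.162.$$

Therefore $\rho<1.25$ and $\prod_{p>2}(1+\vartheta_p\sqrt{p-1})<1.29$. The nontrivial characters together contribute at most

$$1.25\,(0.131+0.66\cdot0.29)=0.403$$

in absolute value. This is less than $0.427$. ∎

Davenport's lemma and Möbius inversion give

$$|\mathcal E(\lambda)|=\mathrm{area}(\mathcal R)\lambda^5/\zeta(10)+O(\lambda^3).$$

We put $X=\lambda^6$ and combine this with (4.1), (4.4) and (6.2).

**Theorem (6.3)** *Let $\mathcal R\subset\mathbb R^2$ be a bounded semi-algebraic set.*

(1) *For every $\epsilon>0$,*

$$\sum_{E\in\mathcal E(X^{1/6})}(|\mathrm{Sel}_2(E)|-3)=C(\mathcal R)X^{3/4}+O(X^{31/42+\epsilon}),$$

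*where*

$$C(\mathcal R)=\frac1{2\zeta(9)}\sum_{\chi^2=1}L(\tfrac12,\chi)\,\kappa_\infty(\chi)\prod_p\frac{\kappa_p(\chi)}{L_p(\frac12,\chi)}.$$

(2) *If $\mathcal R$ has positive area and is invariant under $B\mapsto-B$, then $C(\mathcal R)<0$.*

We record the two cases mentioned in the introduction.

(1) The regions $\{H<1,\ \Delta>0\}$ and $\{H<1,\ \Delta<0\}$ are symmetric. So both constants $C^\pm$ of [ST] are negative.

(2) For the region $\{H<1\}$, the average size of $\mathrm{Sel}_2(E)$ over all elliptic curves of height less than $X$ is

$$3-cX^{-1/12}+O(X^{-2/21+\epsilon})$$

with $c>0$.
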